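\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sm}{\mathsf m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{\mathrm{la}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
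\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[Recovering Banach representations of $\GL_2(F)$]{Recovering unitary Banach representations of $\GL_2(F)$ from their locally analytic vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite extension $F$ of $\QQ_p$, we prove that an admissible unitary Banach representation of $\GL_2(F)$ with a central character is the universal unitary completion of its locally analytic vectors if and only if these vectors are $Z(\fg)$-finite. In particular, passing to locally analytic vectors is fully faithful on such representations with an infinitesimal character, extending a theorem of Colmez--Dospinescu for $\GL_2(\QQ_p)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over a local field, and let $Z(\fg)$ be the center of its enveloping algebra. Over $\mathbb R$, two facts make the unitary dual accessible to algebra. An irreducible unitary representation has an infinitesimal character. It is also determined by its $K$-finite vectors, whose invariant inner product is unique up to a scalar by a theorem of Harish-Chandra.

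Over a $p$-adic field and with $p$-adic coefficients, the corresponding objects are an admissible unitary Banach representation $\Pi$ and its space $\Pi^\la$ of locally analytic vectors. The $p$-adic Langlands program has a version for each of them \cite{EGH}, and one would like to know that nothing is lost in going from the first to the second.

The analogue of the first fact was conjectured by Dospinescu--Schraen \cite{DS}. Fu \cite{Fu} has shown that it fails for the units of the quaternion algebra over $\QQ_p$. This paper is about the second fact, whose analogue is a question of Emerton. Recall from \cite{Eme} that $\Pi$ is the \emph{universal unitary completion} of $\Pi^\la$ if every continuous $G$-map from $\Pi^\la$ to a unitary Banach representation extends continuously to $\Pi$.

\begin{question}\label{question}
When is $\Pi$ the universal unitary completion of $\Pi^\la$?
\end{question}

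Colmez--Dospinescu \cite{CD} proved that this holds for the residually finite length representations of $\GL_2(\QQ_p)$ with a central character. Their proof describes $\Pi^\la$ by $(\varphi,\Gamma)$-modules through the $p$-adic local Langlands correspondence, and that description is special to $\QQ_p$.

We answer Question \ref{question} for $\GL_2(F)$, with no restriction on $F$ or $p$. The answer is that the second fact holds exactly when the first one does. Let $L$ be a sufficiently large finite extension of $\QQ_p$. For an embedding $\sigma:F\to L$, let $\Omega_\sigma\in Z(\fg)$ be the corresponding Casimir operator. All homomorphisms below are continuous.

\begin{theorem}\label{main}
Let $F$ be a finite extension of $\QQ_p$, and let $\Pi$ be an admissible unitary $L$-Banach representation of $G=\GL_2(F)$ with a central character. The following are equivalent.
\begin{enumerate}
\item[(a)] $Z(\fg)$ acts on $\Pi^\la$ through a finite dimensional quotient.
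\item[(b)] For one embedding $\sigma$, a nonzero polynomial in $\Omega_\sigma$ kills $\Pi^\la$.
\item[(c)] $\Pi$ is the universal unitary completion of $\Pi^\la$.
\item[(d)] $\End_G(\Pi^\la)=\End_G(\Pi)$.
\item[(e)] $\End_G(\Pi^\la)$ is finite dimensional.
\end{enumerate}
If $\Pi$ is absolutely irreducible, they hold if and only if $\Pi^\la$ has an infinitesimal character.
\end{theorem}

This gives a $p$-adic version of Harish-Chandra's theorem.

\begin{cor}\label{HC}
Let $\Pi_1,\Pi_2$ be admissible unitary Banach representations of $\GL_2(F)$ with central characters, and suppose that $\Pi_1^\la$ has an infinitesimal character.
\begin{enumerate}
\item We have $\Hom_G(\Pi_1,\Pi_2)=\Hom_G(\Pi_1^\la,\Pi_2^\la)$.
\item If $\Pi_1^\la\simeq\Pi_2^\la$, then $\Pi_1\simeq\Pi_2$.
\item If $\Pi_1$ is irreducible, every nonzero continuous $G$-invariant seminorm on $\Pi_1^\la$ is equivalent to the norm of $\Pi_1$.
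\end{enumerate}
\end{cor}

Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS1} established infinitesimal characters for Hecke eigenspaces in the completed cohomology of Shimura curves, and for the candidates for the local correspondence constructed by patching in \cite{CEGGPS}. So for these representations of $\GL_2(F)$ the Banach side and the analytic side carry the same information.

The situation for the group studied in \cite{Fu} is the opposite one: property (c) fails for all of its infinite dimensional representations (Remark \ref{compact}). We do not treat groups of higher rank, and we leave open the following question.

\begin{question}
Are (a) and (c) equivalent for $\GL_n(F)$?
\end{question}

The consequences of an infinitesimal character for the size of $\Pi$ have been much studied since \cite{DPS2}. Sorgdrager \cite{Sor} used the Casimir operators at varying radii to bound the canonical dimension by $[F:\QQ_p]$. Zhao \cite{Zha} used a ramified torus to prove equality for $p\geq3$ and $\Pi$ infinite dimensional. Finite length theorems have been obtained modulo $p$ in \cite{DLLM} and on the analytic side in \cite{Din}. These works do not compare invariant norms on $\Pi^\la$. We borrow the two ideas just mentioned in \S\ref{casimir}, where we include proofs because we need a weaker hypothesis, all primes $p$, and a family of filtrations.

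We now outline the proof. The main point is the implication (b) $\Rightarrow$ (c), which we prove in the following dual form.

\begin{theorem}\label{dual}
Suppose that $\Pi$ satisfies (b). Then every bounded $G$-stable subset of $(\Pi^\la)'$ is a bounded subset of $\Pi'$.
\end{theorem}

An element $\mu$ of $(\Pi^\la)'$ is a power series converging on an open polydisc, and it lies in $\Pi'$ when its coefficients are bounded. We prove a maximum principle on the Bruhat--Tits tree. If the norm of $\mu$ at a vertex, for a radius close to $1$, is attained by a term of large degree, then its norm at some neighboring vertex is much larger. Over a bounded $G$-stable set the norm is therefore maximized in bounded degree, and this forces the coefficients to be bounded.

The maximum principle is checked on the characteristic variety, which has to be known along a whole edge of the tree. When $F=\QQ_p$ its components at a vertex are rational lines, each contracted by an element of $G$. When $F\neq\QQ_p$ there are further components, whose general points are not contracted by any element of $G$. We handle them by showing that a function on such a component cannot vanish too much in all rational directions at once (Lemma \ref{polynomial} and Proposition \ref{vertex}). A concavity property (Proposition \ref{edge}) then carries this infinitesimal information along the edge. The argument is local and uses no Galois representations, so it is new even for $F=\QQ_p$.

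\section{Notation}\label{notation}
Let $F$ have degree $d$, ramification index $e$, ring of integers $\cO_F$, uniformizer $\varpi$, valuation $v_F$ and residue field $\FF_q$. Let $L$ have ring of integers $\cO$, uniformizer $\pi$ and residue field $k$, with $\val(\pi)=1$. We assume that $L$ contains all conjugates of $F(\sqrt\varpi)$. We fix $\sigma:F\to L$ and use it to regard $\FF_q$ as a subfield of $k$.

Let $G=\GL_2(F)$ and $\fg=\mathrm{Lie}(G)\otimes_{\QQ_p}L$. Put
\[ X^+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad X^0=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\quad X^-=\begin{pmatrix}0&0\\1&0\end{pmatrix}. \]
The index $\epsilon\in\{+,0,-\}$ is identified with $1,0,-1$. For $X\in\mathfrak{sl}_2(F)$, let $X_\sigma\in\fg$ be its $\sigma$-component. Thus
\[ \Omega_\sigma=(X^0_\sigma)^2+X^0_\sigma+X^-_\sigma X^+_\sigma. \]

For a uniform open subgroup $H\subset\SL_2(F)$, let $\Lambda=\cO[[H]]$ and $\bar\Lambda=k[[H]]$, and let $D=D(H,L)$ be the distribution algebra. For a finitely generated $\Lambda[1/p]$-module $M$, put
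\[ \cM=D\otimes_{\Lambda[1/p]}M. \]
A \emph{lattice} in $M$ is a finitely generated $\Lambda$-submodule $M^\circ$ which spans $M$. It is compact, and we write $\bar M=M^\circ/\pi$. We use the following results of \cite{ST}.
\begin{itemize}
\item The functor $M\mapsto\cM$ is exact, and $M$ is a dense subspace of the Fr\'echet space $\cM$.
\item Finitely generated submodules of $D^a$ are closed.
\item If $\Pi$ is as in Theorem \ref{main} and $M=\Pi'$, then $\Pi^\la$ is dense in $\Pi$ and is reflexive, with strong dual $\cM$.
\end{itemize}
In the last case the unit ball of $M$ is a $G$-stable lattice.

We write $\dim$ for the canonical dimension of a finitely generated $\Lambda$-module killed by a power of $\pi$, and we put $\dim M=\dim\bar M$. This is unchanged when $H$ is replaced by an open subgroup. A nonzero module is \emph{pure} if all its nonzero submodules have the same dimension. We need two standard facts about Auslander regular rings, for which see \cite{Bj1} and \cite[Appendix IV]{Bj2}; they apply to $\Lambda$ by \cite{Ven}.
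\begin{enumerate}
\item[(P1)] (Gabber's maximality principle.) If $M$ is pure, every increasing chain of lattices $M^\circ=M_0\subset M_1\subset\cdots$ with $\dim M_{i+1}/M_i<\dim M$ is stationary.
\item[(P2)] Give $\bar\Lambda$ a complete $\ZZ$-filtration whose graded ring is a polynomial ring. Then $\dim N=\dim\gr N$ for every good filtration on a $\bar\Lambda$-module $N$. If $N$ is pure, it has a good filtration for which all associated primes of $\gr N$ have dimension $\dim N$.
\end{enumerate}

\section{A uniform pro-$p$ subgroup of $\GL_2(F)$ and its weighted valuations}
Choose positive rational numbers $\Delta_n$, for $n\in\ZZ$, with $\Delta_{n+e}=p\Delta_n$. Taking them close to $p^{n/e}$, we can arrange that
\begin{equation}\label{rho}
1<\rho\leq\Delta_{n+1}/\Delta_n\leq\rho'<\rho^2\qquad\text{for all }n,
\end{equation}
for some constants $\rho,\rho'$. Put $W(n)=\sum_{j<n}\Delta_j$, and extend $W$ to $\mathbb R$ by linear interpolation. It is increasing and convex, and $W(x+e)=pW(x)$. After rescaling, $W(n)\in\ZZ$ for $n\geq0$.

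The lattice $\fL=\bigoplus_\epsilon\cO_FX^\epsilon$ is stable under the bracket and under $\GL_2(\cO_F)$. From now on
\[ m=6e,\qquad H=\exp(\varpi^m\fL). \]
This is a uniform group, and $\exp$ is additive modulo $H^{p^4}$. Let $\mathcal C\subset\cO_F^\times$ lift an $\FF_p$-basis of $\FF_q$. The elements
\[ \exp(\varpi^ncX^\epsilon),\qquad m\leq n<m+e,\quad c\in\mathcal C,\quad\epsilon\in\{+,0,-\}, \]
form an ordered basis $g_1,\dots,g_{3d}$ of $H$. Put $b_i=g_i-1$.

For $t\in[0,1]$, give the above basis element the weight $w_i(t)=W(n+\epsilon t)$. One should think of $t$ as a point on an edge of the tree. The vector $w(t)$ is an affine function of $t$, and its entries differ by a factor of at most $p^2$. For $R>0$ define
\[ v_{t,R}\Big(\sum_\alpha\lambda_\alpha\mathbf b^\alpha\Big)=\min_\alpha\big(R\val(\lambda_\alpha)+w(t)\cdot\alpha\big). \]
For fixed $t$ and $R\to\infty$, these functions define the topology of $D$. On $\bar\Lambda$ we define $\ord_t$ as the least $w(t)\cdot\alpha$ that occurs. Let $S=k[x_1,\dots,x_{3d}]$.

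\begin{lem}\label{valuation}
For $R$ large and all $t$, the function $v_{t,R}$ is a valuation on $D$ with graded ring $S[\hat\pi^{\pm1}]$, where $x_i$ and $\hat\pi$ are the symbols of $b_i$ and $\pi$. Likewise $\ord_t$ is a valuation on $\bar\Lambda$ with graded ring $S$.
\end{lem}
\begin{proof}
Commutators in $H$ are $p^4$-th powers. Modulo $\pi$, the element $[b_i,b_j]$ therefore lies in the $p^4$-th power of the maximal ideal, which is topologically spanned by the $\mathbf b^\alpha$ with $|\alpha|\geq p^4$ \cite[Ch.~7]{DDMS}. Since $p^4>2p^2$, we get $v_{t,R}([b_i,b_j])>w_i(t)+w_j(t)$ for $R$ large.

Filter $\Lambda$ by the weights of arbitrary words in $\pi$ and the $b_i$. Exchanging two adjacent letters changes a word by an element of larger weight. The weights form a discrete set and $\Lambda$ is complete. So this multiplicative filtration is the one defined by ordered monomials, and its graded ring is $S[\hat\pi]$. The claim for $D$ follows by density, and the same argument applies to $\bar\Lambda$.
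\end{proof}

If $\lambda\in\Lambda$ has nonzero reduction, then for $R$ large its valuation and symbol are those of its reduction. We use this without comment for finite sets of elements.

\begin{lem}\label{group symbols}
For $Y=\sum y_\epsilon X^\epsilon\in\varpi^m\fL$, put $\omega_t(Y)=\min_\epsilon W(v_F(y_\epsilon)+\epsilon t)$. Then $\ord_t(\exp Y-1)=\omega_t(Y)$. For each $\omega$, the class of $\exp Y-1$ in the degree $\omega$ part of $S$ is additive on $\{Y:\omega_t(Y)\geq\omega\}$.
\end{lem}
\begin{proof}
Write $Y=\sum u_i\log g_i$ with $u_i\in\ZZ_p$. If $u_i=up^l$ with $u$ a unit, then $g_i^{u_i}-1$ has symbol $\bar ux_i^{p^l}$. So it suffices to show that $\exp Y-1$ and $\sum_i(g_i^{u_i}-1)$ have the same symbol. Replacing $Y$ by $pY$ raises both symbols to the $p$-th power, so we may assume that some $u_i$ is a unit. The claim then follows from the congruence $\exp Y\equiv\prod g_i^{u_i}$ modulo $H^{p^4}$.
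\end{proof}

For $n\geq m$ and $c\in\cO_F^\times$, the symbol of $\exp(\varpi^ncX^\epsilon)-1$ is thus an additive function of $\bar c\in\FF_q$. It does not depend on $t$, and we write it as
\[ \sum_{\iota:\FF_q\to k}\iota(\bar c)\,x^\epsilon_{n,\iota}. \]
Let $x_n^\epsilon$ be the coefficient of the embedding induced by $\sigma$. It has degree $W(n+\epsilon t)$.

The $x^\epsilon_{n,\iota}$ with $m\leq n<m+e$ are linear coordinates of $S$. Multiplying $Y$ by $p$ shows that $x^\epsilon_{n+e,\iota^p}$ is a nonzero multiple of $(x^\epsilon_{n,\iota})^p$, and that
\begin{equation}\label{periodic}
x^\epsilon_{n+d}=\kappa\,(x^\epsilon_n)^q
\end{equation}
for some $\kappa\in k^\times$ independent of $n$ and $\epsilon$. It follows that $S$ is finite and purely inseparable over the polynomial ring
\[ S'=k[x_n^\epsilon: m\leq n<m+d]. \]
We identify geometric points of $\operatorname{Spec}S$ and of $\operatorname{Spec}S'$ with sequences $\theta_n=(x_n^-,x_n^0,x_n^+)$, for $n\in\ZZ$, satisfying \eqref{periodic}.

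By Lemma \ref{group symbols}, conjugation by $g\in\GL_2(\cO_F)$ preserves $v_{0,R}$ for $R$ large. It acts on the span of $x_n^-,x_n^0,x_n^+$ as it acts on the span of $X^-,X^0,X^+$ in $\fL/\varpi\fL$. In particular it preserves $S'$.

\begin{lem}\label{lie symbols}
Let $u\in S[\hat\pi^{\pm1}]$ be the symbol of $\sigma(\varpi)^{-1}$, and put $R_n=\Delta_n/\val(\sigma\varpi)$. There is $\beta\in L^\times$ such that, for $n$ large and $0\leq t<1$,
\[ v_{t,R_n}(\beta X^\epsilon_\sigma)=W(n)-n\Delta_n+\epsilon t\Delta_n. \]
The symbol of $\beta X^\epsilon_\sigma$ is $u^n(x_n^\epsilon+ux_{n+1}^\epsilon)$ if $\epsilon t=0$. For $0<t<1$ it is $u^nx_n^+$ if $\epsilon=+$, and $u^{n+1}x^-_{n+1}$ if $\epsilon=-$.
\end{lem}
\begin{proof}
For $j=n'+le$ with $m\leq n'<m+e$ and $l\in\ZZ$, put $a_{j,c}=p^l\varpi^{n'}c$. Any $e$ consecutive values of $j$ give a $\QQ_p$-basis of $F$. Its dual basis $a^*_{j,c}$ for the trace does not depend on which values are chosen.

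By the theory of the different, there is $\beta_0\in F^\times$ with $\Tr_{F/\QQ_p}(\beta_0^{-1}x)\equiv\Tr_{\FF_q/\FF_p}(\bar x)$ modulo $p$ for all $x\in\cO_F$. The $a_{j',c}$ with $j-e<j'\leq j$ span $\varpi^{j-e+1}\cO_F$, whose dual lattice is $\beta_0^{-1}\varpi^{-j}\cO_F$. Hence the $\beta_0\varpi^ja^*_{j,c}$ are integral, and their reductions form the basis of $\FF_q$ dual to the reductions of the $\varpi^{-j}a_{j,c}$.

Take $\beta=\sigma(\beta_0)$. In $D$ we have
\[ X^\epsilon_\sigma=\sum_{m\leq n'<m+e}\ \sum_{c\in\mathcal C}\sigma(a^*_{n',c})\log\big(\exp(a_{n',c}X^\epsilon)\big). \]
In each series $\log(1+b_i)$, a term whose exponent is not a power of $p$ has larger valuation than the term whose exponent is its $p$-part. Collect the terms of exponent $p^l$ according to $j=n'+le$. By the duality above they contribute to $\beta X_\sigma^\epsilon$ an element with symbol $u^jx_j^\epsilon$ and valuation $W(j+\epsilon t)-j\Delta_n$. The lemma follows because $W(x)-x\Delta_n$ attains its minimum exactly on $[n,n+1]$.
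\end{proof}

\section{Standard expansions in Iwasawa modules}
Let $M^\circ$ be a lattice in a finitely generated $\Lambda[1/p]$-module $M$. A \emph{presentation} of $M^\circ$ is a choice of generators $m_1,\dots,m_a$ and real shifts $\nu_1,\dots,\nu_a$. We extend $v_{t,R}$ to $D^a$ by giving the $j$-th basis vector the valuation $\nu_j$, and we give $\cM$ the quotient valuation, again denoted $v_{t,R}$. In the same way we obtain a good filtration on $\bar M$, whose graded $S$-module we denote by $\sM_t$.

From now on $O(1)$ denotes a quantity bounded independently of $t$, of the element under consideration, and of $R$, provided $R$ is large. Two presentations of the same lattice give valuations differing by $O(1)$, because the transition matrices have entries in $\Lambda$.

\begin{prop}\label{standard}
Fix a presentation, a point $t\in[0,1]$ and a sign $\pm$, with $t\pm\delta\in[0,1]$ for small $\delta\geq0$. There are $\delta_0>0$ and a set $\Sigma$ of pairs $(\alpha,j)$ with the following properties, for all large $R$.
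\begin{enumerate}
\item Every $\mu\in\cM$ has a unique convergent expansion $\mu=\sum_{\Sigma}\mu_{\alpha,j}\mathbf b^\alpha m_j$. It lies in $M^\circ$ if and only if all $\mu_{\alpha,j}$ lie in $\cO$.
\item For $0\leq\delta\leq\delta_0$,
\[ v_{t\pm\delta,R}(\mu)=\min_\Sigma\big(R\val(\mu_{\alpha,j})+w(t\pm\delta)\cdot\alpha+\nu_j\big). \]
\item The graded module of $\cM$ for $v_{t,R}$ is $\sM_t[\hat\pi^{\pm1}]$, and the monomials in $\Sigma$ give a basis of $\sM_t$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $w'=w(1)-w(0)$. Order the monomials $(\alpha,j)$ first by $w(t)\cdot\alpha+\nu_j$, then by $\pm w'\cdot\alpha$, then lexicographically. This order is compatible with multiplication, and each monomial has finitely many predecessors.

Let $K$ be the kernel of $\Lambda^a\to M^\circ$. As $M^\circ$ is torsion free over $\cO$, the kernel of $\bar\Lambda^a\to\bar M$ is $K/\pi$. By Lemma \ref{valuation}, the first monomials of the nonzero elements of $K/\pi$ form a monomial submodule. It is generated by the first monomials of the reductions of finitely many $r_1,\dots,r_c\in K$. Let $\Sigma$ be its complement.

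Order the terms of an element of $\Lambda^a$ by $v_{t\pm\delta,R}$, breaking ties by the monomial order. For $\delta$ small and $R$ large, the first term of $r_i$ is the one carrying the first monomial of its reduction. Indeed, the terms with a nonunit coefficient have large valuation, and among the terms of larger $w(t)$-weight only finitely many can compete as $\delta$ varies.

Given $x\in\Lambda^a$, we may thus cancel its first term outside $\Sigma$ by subtracting a multiple of some $\mathbf b^\gamma r_i$, without lowering the valuation. Iteration converges to a series $x'$ supported on $\Sigma$, with $x-x'\in K$ and $v_{t\pm\delta,R}(x')\geq v_{t\pm\delta,R}(x)$. The series $x'$ is unique: a nonzero element of $K$ supported on $\Sigma$ could be divided by a power of $\pi$ and reduced modulo $\pi$, contradicting the definition of $\Sigma$.

The projector $x\mapsto x'$ extends by continuity to $D^a$, and its kernel there is the closed submodule $DK$. This proves (1) and (2). Finally, the symbols of the $r_i$ generate $\gr(K/\pi)$. So $\sM_t[\hat\pi^{\pm1}]$ maps onto the graded module of $\cM$, and $\Sigma$ gives a basis of both over $k[\hat\pi^{\pm1}]$.
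\end{proof}

The symbol of $\mu\neq0$ for $v_{t,R}$ is thus a finite sum $\sum_i\hat\pi^i\sm_i$, where $\sm_i\in\sM_t$ is homogeneous of degree $v_{t,R}(\mu)-Ri$. We call the nonzero $\sm_i$ the \emph{leading forms} of $\mu$ at $(t,R)$.

Give $S$ a second grading, in which $x_i$ has degree $w_i(1)-w_i(0)$. In this grading
\begin{equation}\label{second}
x_n^+,\ x_n^0,\ x_n^-\quad\text{have degrees}\quad\Delta_n,\ 0,\ -\Delta_{n-1}.
\end{equation}
For $0\neq\sm\in\sM_t$, let $\wt^+(\sm)$ be the largest $c$ such that $\sm$ is a combination of the generators whose coefficients involve only monomials of second degree $\geq c$. Define $\wt^-$ in the same way from the opposite grading. Proposition \ref{standard} immediately gives the following.

\begin{cor}\label{one sided}
The function $\delta\mapsto v_{t\pm\delta,R}(\mu)$ is concave on $[0,\delta_0]$. For every leading form $\sm$ of $\mu$ at $(t,R)$, it is at most $v_{t,R}(\mu)+\delta\wt^\pm(\sm)$.
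\end{cor}

The two ends of the edge are related by $s=\mathrm{diag}(\varpi,1)$.

\begin{lem}\label{ends}
Suppose that $G$ acts on $M^\circ$, compatibly with its module structure. Then $v_{0,R}(s\mu)\leq v_{1,R}(\mu)+O(1)$ for $\mu\in\cM$.
\end{lem}
\begin{proof}
By density and homogeneity we may assume that $\mu\in M^\circ$. Put $c_i=g_i^p-1$. The symbols of the products $\mathbf c^\gamma\mathbf b^\alpha$ with $0\leq\alpha_i<p$ run through the monomials of $S$. So $s\mu$ is a convergent sum of terms $\lambda\,\mathbf c^\gamma\mathbf b^\alpha m_j$, with $\lambda\in\cO$ and
\[ R\val(\lambda)+p\,w(0)\cdot\gamma\geq v_{0,R}(s\mu)-O(1). \]
We have $s^{-1}g_i^ps\in H$, and Lemma \ref{group symbols} gives $v_{1,R}(s^{-1}c_is)=p\,w_i(0)$. The finitely many elements $s^{-1}\mathbf b^\alpha m_j$ lie in $M^\circ$. Applying $s^{-1}$ to the sum gives the result.
\end{proof}

\section{Modules killed by a polynomial in a Casimir operator}\label{casimir}
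In this section we assume that
\begin{equation}\label{hyp}
P(\Omega_\sigma)\cM=0\quad\text{for some nonconstant }P\in L[X].
\end{equation}
By exactness, this property passes to submodules and quotients of $M$.

\begin{prop}\label{support}
For any presentation of any lattice, the following hold on the support of $\sM_t$, for all $n$.
\begin{enumerate}
\item If $t=0$, then $(x_n^0)^2+x_n^+x_n^-=0$, and $\theta_n,\theta_{n+1}$ are linearly dependent.
\item If $0<t<1$, then $x_n^0=0$ and $x_n^+x_{n+1}^-=0$.
\end{enumerate}
In particular $\dim M\leq d$.
\end{prop}
\begin{proof}
Take $R=R_n$ with $n$ large. Since $(W(n)-n\Delta_n)/R_n\to-\infty$, Lemma \ref{lie symbols} shows that the symbol of $P(\Omega_\sigma)$ is a unit times a power of
\[ (x_n^0+ux_{n+1}^0)^2+(x_n^++ux_{n+1}^+)(x_n^-+ux_{n+1}^-) \]
if $t=0$, and of
\[ (x_n^0+ux_{n+1}^0)^2+ux_n^+x_{n+1}^- \]
if $0<t<1$. This symbol kills $\sM_t[\hat\pi^{\pm1}]$. So these polynomials vanish identically in $u$ on the support of $\sM_t$. By \eqref{periodic} this holds for all $n$, which proves (2).

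For (1), we get that $\theta_n$ and $\theta_{n+1}$ are isotropic and orthogonal. Such vectors are dependent in every characteristic, since the pairing of $(1,z,-z^2)$ with $(1,z',-z'^2)$ is $-(z-z')^2$. Finally, the locus in (2) is a union of coordinate subspaces of dimension $d$ in $\operatorname{Spec}S'$, so $\dim M\leq d$ by (P2).
\end{proof}

For representations with an infinitesimal character and $p\geq3$, the next result is due to Zhao \cite{Zha}.

\begin{prop}\label{bernstein}
If $\dim M<d$, then $M$ is finite dimensional over $L$.
\end{prop}
\begin{proof}
Put $J=X^++\varpi X^-$, $T=\exp(\varpi^m\cO_FJ)$ and $A=\cO[[T]]$. We work at $t=1/2$. By Lemma \ref{group symbols}, $\gr(A/\pi)$ is a polynomial ring in $d$ variables containing the elements $y_n=x_n^++x_{n+1}^-$. On the locus of Proposition \ref{support}(2), the $y_n$ vanish simultaneously only at the origin. Hence $\sM_{1/2}$ is finite over $k[y_n:n\geq m]$, and $M^\circ$ is finite over $A$. Since $\dim M<d$, the annihilator $I$ of $M$ in $A[1/p]$ is nonzero.

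Put $h=J_\sigma/2\sqrt{\sigma\varpi}$. There are root vectors $E^\pm\in\fg$ for $T$ with $\Omega_\sigma=h^2+h+E^-E^+$. The group $T$ acts on $E^+$ by an injective character $\psi$. Let $a\mapsto a^\psi$ be the automorphism of $A$ given by $g\mapsto\psi(g)g$, so that $aE^+=E^+a^\psi$. An element $a\in I$ kills $\cM$ by density. Hence $E^-E^+a^\psi\cM=E^-aE^+\cM=0$. It follows that $P(h^2+h)$ kills the $A$-module $N=I^\psi M$.

We claim that $N$ is finite dimensional. Let $\bar N\subset\bar M$ be the image of $N\cap M^\circ$, and let $x\in N\cap M^\circ$ have nonzero reduction $\bar x$. For $R=R_n$ with $n$ large, the symbol of $x$ is that of $\bar x$. By Lemma \ref{lie symbols}, the symbol of $P(h^2+h)$ is a unit times a power of $y_n$. Using \eqref{periodic}, we see that every element of $\gr\bar N\subset\sM_{1/2}$ is killed by a power of each $y_n$. As $\sM_{1/2}$ is finite over $k[y_n:n\geq m]$, the space $\gr\bar N$ is finite dimensional. This proves the claim.

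Suppose that $M$ is infinite dimensional. The primes $\fp\supset I$ of $A[1/p]$ of largest dimension form a finite set, and they are not maximal ideals. For each of them $M_\fp\neq0$ and $N_\fp=0$, so $I^\psi\subset\fp$. Twisting by $\psi$ therefore permutes these primes, and one of them, say $\fp$, is fixed by $\psi^l$ for some $l\geq1$.

Choose a character $\chi$ of $T$, over a finite extension of $L$, which kills $\fp$. The measures in $\fp$ then vanish on all $\chi\psi^{li}$ with $i\geq0$. These functions span a dense subspace of the continuous functions on $T$, by the Stone--Weierstrass theorem, since $\psi^l$ is injective. So $\fp=0$, contradicting $I\neq0$.
\end{proof}

\begin{cor}\label{pure lattice}
Let $M=\Pi'$, where $\Pi$ satisfies (b). There is a finite dimensional $G$-stable submodule $M_{\rm fin}$ such that $M/M_{\rm fin}$ is either zero or has a $G$-stable lattice whose reduction is pure of dimension $d$.
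\end{cor}
\begin{proof}
The largest submodule of dimension $<d$ of a module is unchanged when $H$ is shrunk. It is therefore $G$-stable whenever $G$ acts. Let $M_{\rm fin}$ be this submodule of $M$. It is finite dimensional by Proposition \ref{bernstein}, and the quotient is zero or pure of dimension $d$.

In the second case, start with a $G$-stable lattice $M_0$ in the quotient. Define $M_{i+1}$ by requiring $\pi M_{i+1}/\pi M_i$ to be the largest submodule of dimension $<d$ of $M_i/\pi M_i$. These lattices are $G$-stable, and the chain is stationary by (P1). Its limit has pure reduction.
\end{proof}

\section{A maximum principle on the tree}
In this section $M$ satisfies \eqref{hyp}, the lattice $M^\circ$ is $G$-stable, and $\bar M$ is pure of dimension $d$. For rational $t$, (P2) provides a presentation for which all associated primes of $\sM_t$ have dimension $d$. We call such a presentation \emph{pure at $t$}.

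The definition of $\wt^+$ makes sense for any second $\ZZ$-grading of $S$ which is compatible with the first and for which $S'$ is a graded subring. We call the resulting functions \emph{weight functions}. Each of them is also defined on the coordinate ring $k[Y]$ of a closed cone $Y\subset\operatorname{Spec}S'$, using the generator $1$.

\begin{lem}\label{components}
Fix a presentation which is pure at $t$, and finitely many weight functions. For every nonzero homogeneous $\sm\in\sM_t$ there are an irreducible component $Y$ of the support, of dimension $d$, and a nonzero homogeneous $\phi\in k[Y]$ such that
\[ \deg\phi=\deg\sm+O(1)\qquad\text{and}\qquad\wt(\sm)\leq\wt(\phi)+O(1) \]
for each of these weight functions.
\end{lem}
\begin{proof}
As an $S'$-module, $\sM_t$ has no embedded primes. So it has a finite filtration by graded submodules $\mathsf N_i$ whose successive quotients are torsion free over rings $k[Y]$ as in the statement. We can therefore find finitely many homogeneous maps $\lambda:\mathsf N_i\to k[Y]$ such that each nonzero $\sm$ lies in the domain of one of them and is not killed by it. Take $\phi=\lambda(\sm)$.

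A weight function filters $\sM_t$, and the Rees module is finite over the noetherian Rees ring of $S'$. The same then holds for the induced filtration on $\mathsf N_i$. So $\lambda$ lowers weights by at most a constant.
\end{proof}

\begin{prop}\label{edge}
Fix any presentation. If $\sm$ is a leading form of $\mu\in\cM$ at $(0,R)$, then
\[ v_{1,R}(\mu)\leq v_{0,R}(\mu)+\wt^+(\sm)+O(1). \]
\end{prop}
\begin{proof}
We first show that every $t\in(0,1)$ admits a presentation and a constant $C_t\geq0$ with
\begin{equation}\label{kink}
\wt^+(\mathsf n)+\wt^-(\mathsf n)\leq C_t\qquad\text{for all nonzero homogeneous }\mathsf n\in\sM_t.
\end{equation}
If $t$ is irrational, take all shifts equal to zero. The degree $w(t)\cdot\alpha$ then determines the second degree, so the sum is zero. If $t$ is rational, take a presentation which is pure at $t$. By Proposition \ref{support}(2), each component $Y$ of dimension $d$ is a coordinate subspace. Hence $\wt^+(\phi)+\wt^-(\phi)\leq0$ for nonzero $\phi\in k[Y]$, and Lemma \ref{components} gives \eqref{kink}.

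For this presentation, Corollary \ref{one sided} and \eqref{kink} show that
\[ x\longmapsto v_{x,R}(\mu)-\tfrac12C_t|x-t| \]
is concave on a neighborhood of $t$ which does not depend on $\mu$ or $R$. At $t=0$ and $t=1$, the corollary gives concavity on a one-sided neighborhood directly.

Return to the given presentation, and put $V(x)=v_{x,R}(\mu)$. By compactness, $[0,1]$ is covered by finitely many fixed relatively open intervals, on each of which $V$ differs from a concave function by $O(1)$. So for a fixed large integer $l$ we have
\[ V\big(\tfrac{i+1}l\big)-V\big(\tfrac il\big)\leq V\big(\tfrac il\big)-V\big(\tfrac{i-1}l\big)+O(1)\qquad(0<i<l). \]
Summing gives $V(1)-V(0)\leq l\,(V(1/l)-V(0))+O(1)$. We conclude by Corollary \ref{one sided} at $t=0$.
\end{proof}

We need an elementary lemma for the estimate at a vertex. Let $\eta$ and $\zeta$ be vectors of positive weights, and let $0\neq Q\in k[z_1,\dots,z_r]$. Write $\deg_\eta Q$ for the largest $\eta$-weight of a monomial of $Q$. For $a\in\FF_q$, write $\mult_{\zeta,a}Q$ for the least $\zeta$-weight of a monomial in the expansion of $Q$ in $z_1-a,\dots,z_r-a$.

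\begin{lem}\label{polynomial}
Put $\eta_{r+1}=q\eta_1$ and $\zeta_{r+1}=q\zeta_1$. Suppose that both sequences are strictly increasing and that $\eta_{b+1}\geq\rho^2\zeta_b$ for $1\leq b\leq r$. Then there is $a\in\FF_q$ with
\[ \deg_\eta Q\geq\rho^2\mult_{\zeta,a}Q. \]
\end{lem}
\begin{proof}
Put $y_b=z_{b+1}-z_b$ for $1\leq b\leq r$, where $z_{r+1}=z_1^q$. Since $z_b=z_1+y_1+\dots+y_{b-1}$ and $z_1^q-z_1=y_1+\dots+y_r$, we can write
\[ Q=\sum_\gamma y^\gamma Q_\gamma(z_1),\qquad\deg Q_\gamma<q. \]
Among the $\gamma$ with $Q_\gamma\neq0$, choose one for which $\zeta\cdot\gamma$ is least. Then choose $a\in\FF_q$ with $Q_\gamma(a)\neq0$.

At $a$, the term of least $\zeta$-weight of $y_b$ is $-(z_b-a)$. Hence $\mult_{\zeta,a}Q=\zeta\cdot\gamma$. The term of largest $\eta$-weight of $y_b$ is $z_{b+1}$. So the products $y^{\gamma'}z_1^j$ with $j<q$ have distinct top monomials, and
\[ \deg_\eta Q\geq\sum_b\gamma_b\eta_{b+1}\geq\rho^2\,\zeta\cdot\gamma.\qedhere \]
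\end{proof}

The edges at our vertex are indexed by $\PP^1(\FF_q)$. Put
\[ k_a=\begin{pmatrix}1&0\\ [a]&1\end{pmatrix}\quad(a\in\FF_q),\qquad k_\infty=\begin{pmatrix}0&1\\1&0\end{pmatrix}, \]
where $[a]$ is the Teichm\"uller lift. Let $\wt_a$ be the weight function obtained by transporting the second grading by $x\mapsto k_a^{-1}xk_a$. By \eqref{second}, the elements of degrees $\Delta_n$, $0$, $-\Delta_{n-1}$ for this grading are respectively
\begin{equation}\label{twisted}
\begin{array}{llll}
x_n^++2ax_n^0-a^2x_n^-,\quad&x_n^0-ax_n^-,\quad&x_n^-\quad&\text{if }a\in\FF_q,\\[2pt]
x_n^-,&x_n^0,&x_n^+&\text{if }a=\infty.
\end{array}
\end{equation}

\begin{prop}\label{vertex}
Fix a presentation which is pure at $0$. There is $c>0$ such that every nonzero homogeneous $\sm\in\sM_0$ satisfies
\[ \min_{a\in\PP^1(\FF_q)}\wt_a(\sm)\leq-c\deg\sm+O(1). \]
\end{prop}
\begin{proof}
By Lemma \ref{components}, it suffices to prove this for nonzero homogeneous $\phi\in k[Y]$, where $Y$ is a component of dimension $d$ of the locus in Proposition \ref{support}(1). Put $c_0=\min_n\Delta_{n-1}/W(n)>0$.

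Stratify this locus by the $d$-periodic set $Z=\{n:\theta_n=0\}$. Call the maximal intervals in the complement of $Z$ \emph{blocks}. On each block the vectors $\theta_n$ span a single isotropic line. We discuss two cases.

\emph{The set $Z$ is empty.} By \eqref{periodic} the line is defined over $\FF_q$. So for some $a\in\PP^1(\FF_q)$, the component $Y$ is the affine space on which the first two elements in \eqref{twisted} vanish for all $n$. The third elements are coordinates on $Y$, and therefore $\wt_a(\phi)\leq-c_0\deg\phi$.

\emph{The set $Z$ is not empty.} The dimension of the stratum is the number of nonzero $\theta_n$ in a period plus the number of blocks in a period. This is at most $d$, with equality exactly when $Z$ contains no two consecutive integers. So we may assume that this is the case.

Let $[n_b,l_b]$, for $1\leq b\leq r$, be the successive blocks of one period, with $n_1\leq m$. Then $n_{b+1}=l_b+2$, where $n_{r+1}=n_1+d$. The ring $k[Y]$ embeds in a polynomial ring $k[\xi_n,z_b]$ by
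\[ (x_n^-,x_n^0,x_n^+)\longmapsto\xi_n\,(1,z_b,-z_b^2)\qquad(n_b\leq n\leq l_b), \]
with $\theta_n\mapsto0$ for $n\in Z$, and extended to later periods by \eqref{periodic}. Here $\xi_n$ has degree $W(n)$ and $z_b$ has degree $0$. Put
\[ \zeta_b=\tfrac12(\Delta_{l_b}+\Delta_{l_b-1}),\qquad\eta_b=\tfrac12(\Delta_{n_b}+\Delta_{n_b-1}). \]
Since $n_{b+1}=l_b+2$ and $\Delta_{n+d}=q\Delta_n$, these weights satisfy the hypotheses of Lemma \ref{polynomial}, by \eqref{rho}.

Define monomial valuations on $k[\xi_n,z_b]$ by
\begin{align*}
\mathsf v_a(\xi_n)&=-\Delta_{n-1},&\mathsf v_a(z_b-a)&=\zeta_b\qquad(a\in\FF_q),\\
\mathsf v_\infty(\xi_n)&=\Delta_n,&\mathsf v_\infty(z_b)&=-\eta_b.
\end{align*}
Let $n_b\leq n\leq l_b$. For $a\in\FF_q$, the three elements in \eqref{twisted} map to $-\xi_n(z_b-a)^2$, $\xi_n(z_b-a)$ and $\xi_n$. Their valuations are at least $\Delta_n$, $0$ and $-\Delta_{n-1}$, because $n\leq l_b$. For $a=\infty$ they map to $\xi_n$, $\xi_nz_b$ and $-\xi_nz_b^2$, and the same bounds hold because $n\geq n_b$. In the next period both sides are multiplied by $q$. Consequently $\wt_a(\phi)\leq\mathsf v_a(\phi)$ for all $a\in\PP^1(\FF_q)$.

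Choose a monomial $\prod\xi_n^{N_n}$ whose coefficient $Q(z)$ in $\phi$ is nonzero. Then $\deg\phi=\sum N_nW(n)$, and
\[ \mathsf v_a(\phi)\leq-\sum N_n\Delta_{n-1}+\mult_{\zeta,a}Q,\qquad\mathsf v_\infty(\phi)\leq\sum N_n\Delta_n-\deg_\eta Q. \]
For the element $a$ given by Lemma \ref{polynomial}, we obtain from \eqref{rho}
\[ \rho^2\wt_a(\phi)+\wt_\infty(\phi)\leq-\sum N_n(\rho^2\Delta_{n-1}-\Delta_n)\leq-(\rho^2-\rho')c_0\deg\phi. \]
So one of the two weights is at most $-c\deg\phi$, with $c=(\rho^2-\rho')c_0/(\rho^2+1)$.
\end{proof}

We can now state the maximum principle. Recall that a smaller valuation means a larger norm.

\begin{theorem}\label{maximum}
Fix a presentation which is pure at $0$. There are $c,C,R^*>0$ with the following property. If $R\geq R^*$ and $\mu\in\cM$ has a leading form of degree $N$ at $(0,R)$, then for some $a\in\PP^1(\FF_q)$
\[ v_{0,R}(sk_a\mu)\leq v_{0,R}(\mu)-cN+C. \]
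\end{theorem}
\begin{proof}
Let $\sm$ be the leading form, and choose $a$ by Proposition \ref{vertex}. Consider the presentation with generators $k_am_j$ and the same shifts. Since conjugation by $k_a$ preserves $v_{0,R}$ on $D$, the element $k_a\mu$ has valuation $v_{0,R}(\mu)$ for this presentation. Its leading form corresponding to $\sm$ has $\wt^+$ equal to $\wt_a(\sm)$.

Apply Proposition \ref{edge} to these $q+1$ presentations, and return to the original one. We get
\[ v_{1,R}(k_a\mu)\leq v_{0,R}(\mu)+\wt_a(\sm)+O(1)\leq v_{0,R}(\mu)-cN+O(1). \]
Lemma \ref{ends} completes the proof.
\end{proof}

\section{Recovering the representations}
\begin{proof}[Proof of Theorem \ref{dual}]
Put $M=\Pi'$, and let $\cB\subset\cM$ be bounded and $G$-stable. Take $M_{\rm fin}$ as in Corollary \ref{pure lattice}. The kernel of $\cM\to D\otimes(M/M_{\rm fin})$ is the finite dimensional space $M_{\rm fin}$. If the image of $\cB$ is bounded in $M/M_{\rm fin}$, then $\cB$ lies in the sum of a lattice of $M$ and a bounded subset of $M_{\rm fin}$. So we may assume that $M$ has a $G$-stable lattice with pure reduction of dimension $d$, and that $\cB$ contains a nonzero element.

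Fix a presentation which is pure at $0$. Take $R^*$ large enough for Theorem \ref{maximum} and for Proposition \ref{standard} at $t=0$. As $\cB$ is bounded,
\[ U(R)=\inf_{\mu\in\cB}v_{0,R}(\mu) \]
is finite for each $R\geq R^*$. Given such an $R$, choose $\mu\in\cB$ with $v_{0,R}(\mu)\leq U(R)+1$. Let $\hat\pi^i\sm$ be a nonzero term of its symbol, with $\sm$ of degree $N$, so that $v_{0,R}(\mu)=Ri+N$.

All the elements $sk_a\mu$ lie in $\cB$. Theorem \ref{maximum} therefore gives $N\leq N_0$, where $N_0=(C+1)/c$ does not depend on $R$. The standard expansion of $\mu$ has a coefficient of valuation $i$ in degree $N$. Hence $U(R^*)\leq R^*i+N_0$, so $i$ is at least an integer $i_0$ independent of $R$. It follows that
\[ U(R)\geq Ri_0+\min_j\nu_j-1\qquad\text{for all }R\geq R^*. \]

Now let $\mu'$ be any element of $\cB$. Each coefficient of its standard expansion satisfies
\[ R\val(\mu'_{\alpha,j})+w(0)\cdot\alpha+\nu_j\geq U(R). \]
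Dividing by $R$ and letting $R\to\infty$ gives $\val(\mu'_{\alpha,j})\geq i_0$. Thus $\cB\subset\pi^{i_0}M^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (a) $\Rightarrow$ (b) is clear.

Assume (b), and let $\|\cdot\|'$ be a continuous $G$-invariant seminorm on $\Pi^\la$. The set
\begin{equation}\label{polar}
\cB=\{\mu\in\cM:|\mu(x)|\leq\|x\|'\text{ for all }x\in\Pi^\la\}
\end{equation}
is $G$-stable and equicontinuous, hence bounded. By Theorem \ref{dual} it is bounded in $\Pi'$. By the Hahn--Banach theorem, $\|\cdot\|'$ is bounded by a multiple of the norm of $\Pi$. As $\Pi^\la$ is dense, this proves (c).

Assume (c). Every endomorphism of $\Pi^\la$, viewed as a map to $\Pi$, extends to $\Pi$. This proves (d).

Assume (d), and let $m_1,\dots,m_a$ generate $M=\Pi'$. By duality, $\End_G(\Pi^\la)$ is the space of $G$-equivariant $\Lambda$-linear maps $M\to\cM$. Evaluation at the $m_j$ identifies it with a closed subspace of the Fr\'echet space $\cM^a$. By (d) this subspace lies in $M^a$, which is a countable union of compact subsets of $\cM^a$. By Baire's theorem it is locally compact, hence finite dimensional. This proves (e).

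Finally (e) implies (a), because $Z(\fg)$ acts by continuous $G$-endomorphisms. If $\Pi$ is absolutely irreducible, then $\End_G(\Pi)=L$ by \cite{DS}. So (d) gives an infinitesimal character, and an infinitesimal character gives (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{HC}]
Part (1) follows from property (c) for $\Pi_1$. In (2), the space $\Pi_2^\la$ also has an infinitesimal character, so (1) applies to the isomorphism and to its inverse.

For (3), the set $\cB$ of \eqref{polar} is a nonzero $G$-stable $\Lambda$-submodule of $\cM$. By Theorem \ref{dual} it is a bounded subset of $\Pi_1'$. Since $\Pi_1$ is irreducible, $\cB$ spans $\Pi_1'$. It is therefore a lattice, and the seminorm is equivalent to the norm of $\Pi_1$.
\end{proof}

\begin{rem}
Let $B$ be a Borel subgroup of $G$. If $\cB\subset\cM$ is bounded and $B$-stable, then $\GL_2(\cO_F)\cB$ is bounded and $G$-stable. So under (b), $\Pi$ is even the universal unitary completion of $\Pi^\la$ as a representation of $B$.
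\end{rem}

\begin{rem}\label{compact}
Let $G$ be compact modulo its center, such as the unit group of a quaternion division algebra, and let $\Pi$ be admissible and unitary with a central character. For each $\mu\in(\Pi^\la)'$, the function $x\mapsto\sup_g|\mu(gx)|$ is a continuous invariant seminorm on $\Pi^\la$. So (c) forces $(\Pi^\la)'=\Pi'$, and the Baire argument above shows that $\Pi$ is finite dimensional.
\end{rem}

\end{document}
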